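\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\sch}[2]{#1\sqcup\langle #2\rangle}

\title{Real algebraic curves with one non-empty oval\\
in the plane and on the quadric ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the first part of Hilbert's $16$-th problem, in every even degree,
for non-singular real plane curves with at most one non-empty oval. The
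inequalities of Harnack and Petrovsky--Arnold and the congruences modulo $8$
turn out to be the only restrictions, so that Gudkov's table of sextics
extends to all even degrees without exceptions. We obtain the corresponding
classification on the quadric ellipsoid in every even bidegree, where no
congruence appears, and a partial one in odd bidegrees. The curves are
patchworked from simple Harnack curves, from smoothings of the singularities
$x^a+y^b$, and from trigonal curves attached to ideal hyperbolic polygons.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a non-singular real algebraic curve on a real algebraic surface
$X$. The topological type of the pair $(\R X,\R A)$ is the \emph{real scheme}
of $A$. The first part of Hilbert's $16$-th problem asks which real schemes
occur in a given degree. For plane curves the answer is known up to degree $7$
\cite{Gud74,Vir80}; in degree $8$ it is unknown even for maximal curves
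\cite{Ore02}. For curves of bidegree $(d,d)$ on the quadric ellipsoid, that is,
sections of a sphere by surfaces of degree $d$, it was found by Gudkov and
Shustin for $d\le4$ \cite{GS80} and by Manzaroli for $d=5$ \cite{Man18}. In
this paper we let the degree be arbitrary and bound the number of non-empty
ovals instead.

If $A$ has genus $g$, then $\R A$ has at most $g+1$ components (the
Harnack--Klein inequality). The curve is an \emph{$(M-i)$-curve} if it has
$g+1-i$ of them, and an \emph{$M$-curve} if $i=0$. We have $g=(k-1)(2k-1)$ for
a plane curve of degree $2k$, and $g=(d-1)^2$ in bidegree $(d,d)$.

\subsection{Schemes with one non-empty oval}

For $\alpha,\beta\ge0$, the real scheme $\sch{\alpha}{\beta}$ consists of one
oval, of $\alpha$ empty ovals outside it and of $\beta$ empty ovals inside it.
These are all the non-empty schemes with at most one non-empty oval. On a
sphere, $\sch{\alpha}{\beta}$ and $\sch{\beta}{\alpha}$ coincide.

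Hilbert's original question belongs to this family: the real part of a plane
sextic is empty, or a nest of depth three, or of the form
$\sch{\alpha}{\beta}$. Gudkov's table \cite{Gud74} lists the pairs
$(\alpha,\beta)$ which occur. In degree $8$ the five $M$-schemes of this form
allowed by the classical restrictions are known to exist (see \cite{Ore02}).
In arbitrary even degree, particular series are known: those of Harnack and
Hilbert, and Viro's $M$-curves of degree $2k$ with $k$ even and
$\beta=\frac32k(k-1)+1$ \cite{Vir80}. Many further $M$-curves can be obtained
by Haas' twists \cite{Haa97}. We do not know of a complete list in any degree
above $8$.

\subsection{Main results}

\begin{thm}[Plane curves]\label{thm:plane}
Let $k\ge3$ and $g=(k-1)(2k-1)$. The real scheme $\sch{\alpha}{\beta}$ is
realized by a non-singular real plane curve of degree $2k$ if and only if
\begin{enumerate}
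\item[(1)] $\alpha+\beta\le g$;
\item[(2)] $\alpha\le\frac32k(k-1)$ and $\beta\le\frac32k(k-1)+1$;
\item[(3)] $\alpha+1-\beta\equiv k^2\pmod8$ when $\alpha+\beta=g$, and
$\alpha+1-\beta\equiv k^2\pm1\pmod8$ when $\alpha+\beta=g-1$.
\end{enumerate}
\end{thm}
\begin{proof}
The conditions are necessary by Corollary \ref{cor:plane-restr} and sufficient
by Proposition \ref{prop:final-plane}.
\end{proof}

\begin{thm}[Even bidegrees]\label{thm:even}
Let $d\ge6$ be even. The real scheme $\sch{\alpha}{\beta}$ is realized by a
non-singular real curve of bidegree $(d,d)$ on the ellipsoid if and only if
\[
\alpha+\beta\le(d-1)^2\qquad\text{and}\qquad
\max(\alpha,\beta)\le\tfrac34d^2-d+1 .
\]
\end{thm}
\begin{proof}
Necessity is the Harnack--Klein inequality together with Proposition
\ref{prop:ell-restr}. The curves are constructed in Proposition
\ref{prop:final-even}.
\end{proof}

\begin{thm}[Odd bidegrees]\label{thm:odd}
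Let $d\ge3$ be odd and let $\max(\alpha,\beta)\le\frac14(d-1)(3d-1)$. The real
scheme $\sch{\alpha}{\beta}$ is realized in bidegree $(d,d)$ on the ellipsoid
if and only if it satisfies the Harnack--Klein inequality and Mikhalkin's
congruences (Theorem \ref{thm:mikh}).
\end{thm}
\begin{proof}
Only existence has to be shown; this is Proposition \ref{prop:final-odd}.
\end{proof}

Let $p$ (resp.\ $n$) be the number of even (resp.\ odd) ovals of a plane
curve, that is, of ovals lying inside an even (resp.\ odd) number of others.
Ragsdale's conjecture, as corrected by Viro, was that
$p,n\le\frac32k(k-1)+1$. It fails in general \cite{Ite93,Bru06}. Theorem
\ref{thm:plane} describes exactly what happens within these bounds.

\begin{cor}\label{cor:pn}
Let $k\ge3$, $1\le p\le\frac32k(k-1)+1$ and $0\le n\le\frac32k(k-1)+1$. A
curve of degree $2k$ with $p$ even and $n$ odd ovals exists if and only if
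$(p,n)$ satisfies the Harnack--Klein inequality and the congruences of Theorem
\ref{thm:classical}. In particular, Petrovsky's inequality
$n-p\le\frac32k(k-1)$ is sharp for every $k\ge4$.
\end{cor}
\begin{proof}
Take $\alpha=p-1$ and $\beta=n$. For the last claim take $p=1$ and
$n=\frac32k(k-1)+1$; then $p+n\le g-1$, so no congruence applies.
\end{proof}

For even $k$ the last claim goes back to \cite{Vir80}; for odd $k$ we have not
found it in the literature.

\begin{rem}
Theorem \ref{thm:odd} is not a full classification: for $d\ge7$ we do not
decide whether $\max(\alpha,\beta)$ can exceed $\frac14(d-1)(3d-1)$. We do not
treat plane curves of odd degree (see \cite{FLT14}), and we do not distinguish
separating from non-separating curves.
\end{rem}

\subsection{Structure of the paper}

Section \ref{sec:restr} collects the restrictions, all of which are classical.
Section \ref{sec:tools} sets up the tools, and Section \ref{sec:constr}
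contains the constructions.
\begin{itemize}
\item In Section \ref{subsec:corners} we smooth $x^a+y^b$, for $a,b$ odd, in
many ways. A central symmetry exchanges the two sides of the real branch, so
half of a table of smoothings gives the whole table. This drives an induction
which starts at $x^5+y^3$.
\item In Section \ref{subsec:trigonal} we reach the largest values of $\beta$
in the plane, using curves of degree $2k$ with a point of multiplicity $2k-3$.
\item In Section \ref{subsec:seeds} we place curves of bidegree $(3,3)$ in
four ways with respect to a circle. They account for the four residues of
$\alpha$ modulo $4$ in Theorem \ref{thm:even}.
\item In Section \ref{subsec:final} we check that these constructions leave no
gap.
\end{itemize}

\section{Restrictions}\label{sec:restr}

\subsection{Restrictions in the plane}

Let $p^-$ (resp.\ $n^-$) be the number of even (resp.\ odd) ovals which bound
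from the outside a component of $\R P^2\setminus\R A$ of negative Euler
characteristic.

\begin{thm}[see \cite{Wil78,Vir86}]\label{thm:classical}
Let $A$ be a non-singular real plane curve of degree $2k$.
\begin{enumerate}
\item[(1)] (Petrovsky, Arnold.) $p-n^-\le\frac32k(k-1)+1$ and
$n-p^-\le\frac32k(k-1)$.
\item[(2)] (Gudkov, Rokhlin.) If $A$ is an $M$-curve, then
$p-n\equiv k^2\pmod8$.
\item[(3)] (Gudkov, Krakhnov, Kharlamov.) If $A$ is an $(M-1)$-curve, then
$p-n\equiv k^2\pm1\pmod8$.
\end{enumerate}
\end{thm}

For $\sch{\alpha}{\beta}$ we have $p=\alpha+1$, $n=\beta$, $n^-=0$ and
$p^-\le1$. With the Harnack--Klein inequality this gives the following.

\begin{cor}\label{cor:plane-restr}
Conditions (1)--(3) of Theorem \ref{thm:plane} are necessary.
\end{cor}

\subsection{Restrictions on the ellipsoid}

A curve $A=\{F=0\}$ on the ellipsoid $X$ cuts the sphere $\R X$ into the
halves $B_\pm=\{\pm F\ge0\}$. If its scheme is $\sch{\alpha}{\beta}$, their
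Euler characteristics are $1\pm(\alpha-\beta)$.

\begin{thm}[\cite{Mik94}]\label{thm:mikh}
Let $A$ have bidegree $(d,d)$ with $d$ odd. Then
$\chi(B_\pm)\equiv\frac{d^2+1}2\pmod8$ if $A$ is an $M$-curve, and
$\chi(B_\pm)$ is congruent to one of $\frac{d^2+1}2\pm1$ modulo $8$ if $A$ is
an $(M-1)$-curve.
\end{thm}

The next bound is the strengthened Petrovsky inequality on the ellipsoid
(compare \cite{DK00}). We recall Arnold's argument \cite{Arn71} to fix the
constant.

\begin{prop}\label{prop:ell-restr}
If $d$ is even and $A$ realizes $\sch{\alpha}{\beta}$ in bidegree $(d,d)$,
then $\alpha,\beta\le\nu$, where $\nu=\frac34d^2-d+1$.
\end{prop}
\begin{proof}
By symmetry it suffices to bound $\alpha$. Choose $F$ negative inside the
$\beta$ empty ovals. Let $Y\to X$ be the double cover $w^2=F$, let $\tau$ be
its deck transformation and $c$ the real structure whose real part lies over
$B_+$. The surface $Y$ is simply connected, with $\chi(Y)=2g+6$ and
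$h^{2,0}(Y)=(\frac d2-1)^2$. So $H=\ker(1+\tau_*)\subset H_2(Y;\R)$ has
dimension $2g+2$. The intersection form on $H$ is positive on the part of type
$(2,0)+(0,2)$ and negative on the part of type $(1,1)$. The latter has
dimension $2g+2-2h^{2,0}=2\nu$.

The trace of $c_*$ on the positive part is zero. By the Lefschetz formula for
$c$ and $c\tau$, its trace on $H$ is $\chi(B_+)-\chi(B_-)=2(\alpha-\beta)$.
Hence the $(-1)$-eigenspace of $c_*$ in $H$ has negative index
$\nu-\alpha+\beta$. The $\beta$ negative discs lift to disjoint spheres of
self-intersection $-2$. They are fixed by $c\tau$ and reversed by $\tau$, so
their classes lie in this eigenspace. Thus $\beta\le\nu-\alpha+\beta$.
\end{proof}

\section{Construction tools}\label{sec:tools}

\subsection{Shapes and tables}

\begin{defn}
Let $F$ be a polynomial on $\R^2$ or on the sphere, or a form of even degree
on $\R P^2$, with non-singular real zero set. We say that $F$ has \emph{shape}
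$(u,v)$ if this set consists of one \emph{main component} and of the
boundaries of $u+v$ closed discs, disjoint from each other and from the main
component, with $F>0$ inside $u$ of the discs and $F<0$ inside the other $v$.
Their boundaries are called \emph{positive} and \emph{negative ovals}.
\end{defn}

On the sphere, shape $(u,v)$ means the real scheme $\sch{u}{v}$. In $\R P^2$
it means $\sch{u}{v}$ if $\{F<0\}$ is non-orientable, and $\sch{v}{u}$ if
$\{F>0\}$ is non-orientable. Non-real singular points can be removed by a
small perturbation, and we ignore them.

We order pairs of integers coordinatewise.

\begin{defn}
Let $u,v,s\ge0$ be integers with $u\ge4s$. The \emph{table} $\G(u,v;s)$ is the
set of pairs in $\Z_{\ge0}^2$ which are less than or equal to one of the
\emph{generators}
\[
(u-4i,\ v+4i),\quad 0\le i\le s,\qquad\qquad
(u-4i-3,\ v+4i+1),\quad 0\le i<s .
\]
\end{defn}

For example, Gudkov's table is $\G(9,1;2)$.

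\begin{lem}\label{lem:table}
\begin{enumerate}
\item[(1)] A pair $(u',v')\in\Z_{\ge0}^2$ lies in $\G(u,v;s)$ if and only if
$u'\le u$, $v'\le v+4s$, $u'+v'\le u+v$, and moreover $v'\equiv v\pmod4$ when
$u'+v'=u+v$, and $v'\equiv v$ or $v-1\pmod 4$ when $u'+v'=u+v-1$.
\item[(2)] $\G(u_1+u_2,v_1+v_2;s_1+s_2)\subset
\G(u_1,v_1;s_1)+\G(u_2,v_2;s_2)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Necessity is clear, and so is sufficiency when $u'+v'\ge u+v-1$.
Otherwise we may increase the pair until it is $(u-2-t,v+t)$ with
$-2\le t\le4s$. If $t\equiv1\pmod4$ this is a generator. If not, then
$4i-2\le t\le4i$ for some $0\le i\le s$, and the pair is at most
$(u-4i,v+4i)$.

(2) Each generator on the left is a sum of two generators on the right. A
non-negative pair bounded by a sum of two non-negative pairs splits into
non-negative pairs bounded by the summands.
\end{proof}

\subsection{Harnack charts}\label{subsec:harnack}

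A real polynomial with Newton polygon $\Delta$ is \emph{non-degenerate} if it
and its truncations to the edges of $\Delta$ define non-singular curves in
$(\C^*)^2$. Its \emph{chart} records its real zero set and its signs in four
copies of $\Delta$, one for each quadrant. We use Viro's patchworking theorem
\cite{Vir89,Vir06} in two forms.
\begin{itemize}
\item Given a convex subdivision of $\Delta$ and non-degenerate polynomials on
its cells which agree on common faces, the union of their charts is the chart
of a non-degenerate polynomial with Newton polygon $\Delta$. Its truncation to
one chosen cell can be kept unchanged.
\item Suppose that a curve has a semi-quasi-homogeneous singular point with
principal part $F_0$, and that $H=F_0+(\text{terms of lower weight})$ is
non-singular. Adding these terms, suitably rescaled, to the equation replaces
a small disc around the point by a copy of $(\R^2,\{H=0\})$.
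\end{itemize}

Call a lattice point \emph{even} if both its coordinates are even. Put
$\varepsilon(w)=-1$ for even points and $\varepsilon(w)=+1$ for the others.
Let $v(\Delta)$ be the number of even interior lattice points of $\Delta$, and
$u(\Delta)$ the number of the other interior lattice points.

Patchworking trinomials with the signs $\varepsilon$ over a primitive convex
triangulation of $\Delta$ gives the \emph{Harnack chart} of $\Delta$
\cite[Appendix]{Mik00}. In the quadrant $((-1)^j,(-1)^i)$, the point $w=(i,j)$
has sign $\varepsilon(w)$ and all points of other parities have the opposite
sign. So the curve consists of one oval or arc around each lattice point, and
the chart does not depend on the triangulation. In particular:
\begin{itemize}
\item the interior points give $u(\Delta)$ positive and $v(\Delta)$ negative
ovals;
\item the arcs around the boundary points form a single component in the real
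toric surface, the main one;
\item along an edge without even points, any two consecutive roots of the
truncation are joined by an arc which cuts off an empty positive half-disc.
\end{itemize}
A curve with this chart is a simple Harnack curve in the sense of
\cite{Mik00}. We write $T_{a,b}$ for the triangle with vertices $(0,0)$,
$(a,0)$, $(0,b)$. For $\Delta=T_{2k,2k}$ one gets Harnack's $M$-curve in
$\R P^2$, for which $\{F<0\}$ is non-orientable.

\begin{lem}\label{lem:erase}
Let $\Delta$ be a convex lattice polygon. The Harnack chart of $\Delta$, with
any set of its positive and negative ovals erased, is the chart of a
non-degenerate polynomial. If $\Gamma$ is an edge without even points, the
truncation to $\Gamma$ can be any prescribed polynomial with positive
coefficients and simple real roots.
\end{lem}
\begin{proof}
First keep all ovals. Start with a triangle of lattice height one over
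$\Gamma$ and add the other lattice points one at a time, so that the convex
hull gains one lattice point at each step. This gives a convex subdivision
whose other cells are primitive triangles. Use the prescribed truncation on
$\Gamma$ and the signs $\varepsilon$ elsewhere. The admissible truncations
form a connected set, so the chart of the first triangle is its Harnack chart.
Patchworking gives a simple Harnack curve with the required truncation.

Simple Harnack curves with given points on the toric boundary are parametrized
by the areas of the holes of their amoebas. These areas take all non-negative
values, and area zero means that the oval has shrunk to a solitary node. This
is due to Kenyon and Okounkov for the plane \cite{KO06} and to Olarte for all
polygons \cite[Section 4]{Ola21}. Shrinking all ovals, we get a rational nodal
curve $H=0$ with the same truncations.

Let $R$ be a polynomial supported in the interior of $\Delta$. If $R$ vanishes
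at all nodes, then $R\,dx/(xy\,\partial_yH)$ is a holomorphic form on the
normalization $\C P^1$, so $R=0$. There are as many nodes as interior lattice
points, so $R$ can take arbitrary signs at the nodes. For small $t>0$, the
polynomial $H+tR$ restores the ovals we choose and erases the others.
\end{proof}

\subsection{Inserting a chart along the equator of the ellipsoid}

Let $\R X$ be the sphere $z_1^2+z_2^2+z^2=1$. Parametrize its equator
$E=\{z=0\}$ by $(z_1,z_2)=\frac{(1-x^2,\,2x)}{1+x^2}$, $x\in\R P^1$. For
$0\le j<d$, let $\Delta_{d,j}$ be the polygon with vertices $(0,0)$, $(2d,0)$,
$(2j,d-j)$, $(0,d-j)$. A polynomial $H$ with this Newton polygon defines the
function $(1+x^2)^{-d}H(x,(1+x^2)\zeta)$ on the cylinder $E\times\R$.

\begin{prop}\label{prop:insert}
Let $K$ be a polynomial of degree $j$ on the sphere whose zero set is
non-singular and transverse to $E$. Let $H=\sum a_i(x)y^i$ be non-degenerate,
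with Newton polygon $\Delta_{d,j}$ and $a_{d-j}=(1+x^2)^jK|_E$. Cut the sphere
along $E$, give the two hemispheres the zeros and signs of $z^{d-j}K$, and
insert between them the cylinder with the zeros and signs of $H$. The result
is realized by a polynomial of degree $d$ on the sphere.
\end{prop}
\begin{proof}
Write $a_i=(1+x^2)^{d-i}A_i|_E$, where $A_i(z_1,z_2)$ has degree at most
$d-i$, and put
\[
F_t=z^{d-j}K+\sum_{i<d-j}t^{\,d-j-i}z^iA_i,\qquad t>0 .
\]
Fix $\rho$ large and $\delta$ small. On $|z|\le\rho t$, set $z=t\zeta$. Then
$t^{j-d}F_t$ tends in $C^1$ to the function defined by $H$ as $t\to0$. On
$|z|\ge\delta$, the function $z^{j-d}F_t$ tends to $K$ in $C^1$. In between,
$z^{j-d}F_t-K$ and its derivative along the parallels are $O(1/\rho)$. So the
zero set there consists of arcs transverse to the parallels, one on each side
of $E$ for each zero of $K|_E$.
\end{proof}

For $j=0$ this is the passage from the quadratic cone to the ellipsoid used in
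\cite[Section 3.2]{Man18}. We also need $j=3$.

\subsection{Trigonal curves and ideal polygons}\label{subsec:polygons}

Let $P,Q$ be real binary forms of degrees $4k-4$ and $6k-6$ without common
zeros. Consider the trigonal curve
\[
W=y^3-3Py+2Q=0,\qquad D=P^3-Q^2 .
\]
A real fiber contains three real points if $D>0$ and one if $D<0$. At a real
zero of $D$ we have $W=(y-r)^2(y+2r)$ with $r^3=Q$. So the two lower roots
meet if $Q<0$, and the two upper roots meet if $Q>0$. A simple zero of $D$
gives a vertical tangent and a double zero gives a node.

Orevkov \cite{Ore03} constructs such curves by prescribing the rational
function $P^3/D$ through a dessin d'enfant. We use his method, with the dessin
encoded by a list of fractions; for the relation between dessins and the
modular group see \cite{Deg12}.

Identify points of $\mathbb Q\cup\{\infty\}$ with primitive vectors of $\Z^2$
up to sign. Let $\Pi$ be an ideal polygon in the upper half-plane with $2k$
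such vertices. Assume that the \emph{weight} $|w\wedge w'|$ of each side
$[w,w']$ is $1$ or $2$. The \emph{order} of a vertex $w$ with neighbours
$w_-,w_+$ is the integer
\[
\omega(w)=\frac{2\,|w_-\wedge w_+|}{|w_-\wedge w|\;|w\wedge w_+|}.
\]

\begin{prop}\label{prop:polygon}
The orders add up to $12(k-1)$. Choose for each vertex $w$ a real monic
polynomial $h_w$ of degree $\omega(w)$. Then there are $P,Q$ as above, and
disjoint conjugation-invariant discs $U_w\subset\C P^1$ placed along $\R P^1$
in the cyclic order of the vertices, such that:
\begin{enumerate}
\item[(1)] all zeros of $D$ lie in the discs, and those in $U_w$ correspond to
the roots of $h_w$, with the same multiplicities and real ones to real ones;
\item[(2)] on the real interval between consecutive discs, $D>0$ if the
corresponding side has weight $1$, and $D<0$ if it has weight $2$;
\item[(3)] $Q$ has no zeros in the discs, and its sign on $U_w\cap\R P^1$
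alternates from one disc to the next.
\end{enumerate}
\end{prop}
\begin{proof}
Let $J$ be the modular invariant, normalized by $J(i)=1$. Its zeros are triple
and the zeros of $J-1$ are double. Under $SL_2(\Z)$, a side of weight $1$ is
equivalent to the line $\operatorname{Re}\tau=0$, where $J\ge1$. A side of
weight $2$ is equivalent to $\operatorname{Re}\tau=\frac12$, where $J\le1$. On
each of these lines $J$ takes the value $1$ exactly once.

Compose $J$ with a conformal map from the upper half-plane onto $\Pi$. By
Schwarz reflection we get a real rational function $f$, with triple zeros and
with $f-1$ having double zeros. Its poles correspond to the vertices. If $w$
is moved to $\infty$, the adjacent sides become vertical lines at distance
$\omega(w)/2$, so the pole has order $\omega(w)$. The polygon has area
$(2k-2)\pi$ and a fundamental domain has area $\pi/3$. Hence
$\deg f=12(k-1)$.

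Near the pole $w$ we have $1/f=\pm t^{\omega(w)}$ in a real local coordinate.
Rescale the roots of $h_w$ so that they are very small. Remove the disc
$\{|1/f|\le\epsilon\}$ around the pole and glue in the disc
$U_w=\{|h_w|\le\epsilon\}$, with the map $\pm1/h_w$. The two coverings of the
boundary circle are equivariantly isomorphic, so we get an equivariant
branched covering of spheres. By the Riemann existence theorem it is again a
real rational function, with the same degree and the same ramification over
$0$ and $1$.

Write it as $P^3/D$, with $P^3-D=Q^2$; a common change of sign of $P$ and $D$
makes $Q$ real. Then (1) holds. Near a real zero of $D$ we have $P>0$, which
gives (2). Each interval between consecutive discs contains one simple zero of
$Q$, which gives (3).
\end{proof}

\section{Construction}\label{sec:constr}

\subsection{Corners}\label{subsec:corners}

Let $a,b\ge3$ be odd and coprime. For $T=T_{a,b}$ put
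$s(T)=\frac14(u(T)-v(T))$.

\begin{defn}
The triangle $T$ is \emph{complete} if $s(T)$ is a non-negative integer and
every pair in $\G(u(T),v(T);s(T))$ is the shape, in $\R^2$, of a
non-degenerate polynomial with Newton polygon $T$ and with truncation
$x^a+y^b$ to the hypotenuse.
\end{defn}

The main component of such a polynomial is its unique unbounded arc.

Let $w$ be an even vertex of a polygon $\Delta$, and suppose that the
primitive vectors $e_1,e_2$ along the edges at $w$ form a basis of $\Z^2$. A
triangle with vertices $w$, $w+ae_1$, $w+be_2$ contained in $\Delta$ is a
\emph{corner of type $T_{a,b}$}. A monomial change of coordinates and a
division by an even monomial identify it with $T_{a,b}$ and preserve the signs
$\varepsilon$. Its four copies form a disc in the real toric surface.

\begin{prop}\label{prop:glue}
Let $T_1,\dots,T_r$ be complete corners of $\Delta$ with disjoint interiors,
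leaving a two-dimensional polygon $\Delta_0$, and let $s=\sum s(T_i)$. For
every $(u,v)\in\G(u(\Delta),v(\Delta);s)$ there is a non-degenerate polynomial
with Newton polygon $\Delta$ whose real curve consists of $u$ positive ovals,
$v$ negative ovals, and the main component of the Harnack chart, moved by an
isotopy inside the discs of the corners.

If $\Gamma$ is a common edge of $\Delta$ and $\Delta_0$ without even points,
the truncation to $\Gamma$ can be prescribed as in Lemma \ref{lem:erase}, and
the empty positive half-discs along $\Gamma$ are preserved.
\end{prop}
\begin{proof}
The hypotenuses of the corners are primitive. So by Lemma \ref{lem:table}(2)
we can write $(u,v)=\sum_{i=0}^r(u_i,v_i)$, with
$(u_0,v_0)\le(u(\Delta_0),v(\Delta_0))$ and with $(u_i,v_i)$ in the table of
$T_i$ for $i\ge1$. On $\Delta_0$ take the polynomial of Lemma \ref{lem:erase}
with $u_0$ positive and $v_0$ negative ovals. On $T_i$ take a polynomial of
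shape $(u_i,v_i)$. The coefficients at the ends of a hypotenuse are positive
on both sides, so they can be matched by a positive rescaling of the variables
of the corner. The subdivision is convex, since it is made by non-crossing
chords.

Had we used Harnack charts on all cells, we would have obtained the Harnack
chart of $\Delta$. In the disc of $T_i$, both choices give a single arc with
the same ends and the same signs on its two sides, together with empty ovals.
This proves the statement.
\end{proof}

\begin{prop}\label{prop:complete}
Let $b=2m+1\ge3$. The triangles $T_{b+2,b}$ and $T_{2b-1,b}$ are complete, and
\[
s(T_{b+2,b})=\Big\lfloor\frac{(m+1)^2}4\Big\rfloor,\qquad
s(T_{2b-1,b})=\frac{m(m+1)}2=\frac{b^2-1}8 .
\]
\end{prop}
\begin{proof}
The triangle $T_{b+2,b}$ has $2m(m+1)$ interior points. For $i,j\ge1$, the
point $(2i,2j)$ is interior exactly when $i+j\le m$, or when $i+j=m+1$ and
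$4j<b$. So $v=\lfloor m^2/2\rfloor$. The triangle $T_{2b-1,b}$ has $4m^2$
interior points, and $(2i,2j)$ is one of them exactly when $i+2j\le2m$. So
$v=m(m-1)$. The values of $s$ follow.

The substitution $H(x,y)\mapsto-H(-x,-y)$ fixes $x^a+y^b$ and turns shape
$(u',v')$ into $(v',u')$. Applied to a Harnack chart, it is one of Haas'
twists \cite{Haa97}.

For $T_{5,3}$ the generators are $(4,0)$, $(0,4)$ and $(1,1)$. Lemma
\ref{lem:erase} and the substitution give all pairs below the first two. The
polynomial $y^3-3y+x(x^2-4)^2$ has three real roots in $y$ over three
intervals, around $x=-2$, $0$ and $2$. The first carries a positive oval, the
last a negative oval, and the middle one a zigzag of the unbounded arc. A
small perturbation is non-degenerate and has shape $(1,1)$. So $T_{5,3}$ is
complete.

Now let $T'\subsetneq T$ be two of our triangles, with $T'$ complete and
$s(T)\le2s(T')$. We claim that $T$ is complete. Write $u,v,s$ for the
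invariants of $T$ and $s'=s(T')$. Proposition \ref{prop:glue} realizes
$\G(u,v;s')$, and a positive rescaling normalizes the truncation. The
substitution then realizes the transposed set. Since $u=v+4s$, transposition
exchanges the generators $(u-4i,v+4i)$ of indices $i$ and $s-i$, and the
generators $(u-4i-3,v+4i+1)$ of indices $i$ and $s-1-i$. As $s\le2s'$, the two
sets cover $\G(u,v;s)$, which proves the claim.

In the sequence $\lfloor(m+1)^2/4\rfloor=1,2,4,6,9,\dots$ each term is at most
twice the previous one. By induction all $T_{b+2,b}$ are complete. Finally
$T_{b+2,b}\subset T_{2b-1,b}$ and
$\frac12m(m+1)\le2\lfloor(m+1)^2/4\rfloor$.
\end{proof}

\subsection{Trigonal construction}\label{subsec:trigonal}

From now on we put
\[
N=\tfrac32k(k-1)=u(T_{2k,2k}),\qquad q=\tfrac12(k-1)(k-2)=v(T_{2k,2k}).
\]
Then $N+q=g$ and $N+1-q=k^2$.

\begin{prop}\label{prop:trigonal}
Let $k\ge4$. Put $\kappa=1$ if $k$ is even and $\kappa=3$ if $k$ is odd. If
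\[
(\beta,\alpha)\in\G\Big(N+1,\ q-\kappa;\ \Big\lfloor\frac{(k-2)^2}4\Big\rfloor\Big)
\qquad\text{and}\qquad\beta\ge2k-4,
\]
then $\sch{\alpha}{\beta}$ is realized by a plane curve of degree $2k$.
\end{prop}
\begin{proof}
Put $m=2k-3$.

\emph{Step 1: the polygon.} The numbers $r=\frac14(2k-7-\kappa)$ and
$c=k-2-\kappa-r$ are non-negative integers. Define fractions
$2=w_1<\dots<w_{k-1}=m-2$, written as vectors, as follows. Start at $(2,1)$
and add $4\cdot(3,1)$, $c$ times. Then pass to $(3,1)$. Then add $(1,0)$,
$\kappa-1$ times. Finally add $4\cdot(1,0)$, $r$ times. There are two kinds of
steps $w\to w'$, and we insert one new vertex in each.
\begin{itemize}
\item In $k-2-\kappa$ steps, $w'=w+4e$ with $|w\wedge e|=1$. Insert $w+2e$.
Both new sides have weight $2$, and the new vertex has order $2$.
\item In $\kappa$ steps, $|w\wedge w'|=1$. Insert $2w+w'$. The new sides have
weights $1$ and $2$, in this order, and the new vertex has order $1$.
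\end{itemize}
Add the vertices $0$, $m$ and $\infty$. The sides $[0,2]$ and $[m-2,m]$ have
weight $2$, and the two sides at $\infty$ have weight $1$. Moreover
$\omega(0)=\omega(m)=1$ and $\omega(\infty)=2m$. The polygon has $2k$
vertices. For instance, when $k=4$ the vertices and their orders are
\[
\infty,\ 0,\ 2,\ \tfrac83,\ \tfrac{14}5,\ \tfrac{31}{11},\ 3,\ 5
\qquad\text{and}\qquad 10,\ 1,\ 4,\ 2,\ 5,\ 1,\ 12,\ 1 .
\]
In general, Proposition \ref{prop:polygon} gives
\[
\sum_i\omega(w_i)=12(k-1)-2m-2-\kappa-2(k-2-\kappa)=6k-4+\kappa .
\]
An order is odd exactly when the two adjacent weights differ. This happens at
$\kappa$ of the $w_i$, and at the others both weights are $2$. Therefore
$\sum\lfloor\omega(w_i)/2\rfloor=3k-2$.

\emph{Step 2: the trigonal curve.} Apply Proposition \ref{prop:polygon}, where
$h_\infty$ has $m$ real double roots and all other $h_w$ have simple roots.
Choose the sign of $Q$ so that $Q<0$ at $\infty$ and at the $w_i$, and $Q>0$
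at the other vertices. The connected components of $\{D\ge0\}$ are then the
following intervals.
\begin{itemize}
\item Intervals inside a disc $U_{w_i}$. The two lower roots meet at both
ends, so each carries a positive oval.
\item Intervals inside the disc of an inserted vertex of order $2$. Each
carries a negative oval.
\item $\kappa$ intervals with $Q$ of opposite signs at the two ends. Over each
the curve is a single zigzag arc.
\item One interval $I$, running from $U_m$ through $U_\infty$ to $U_0$. Over
it there are three real roots $y_1\le y_2\le y_3$. The roots $y_2,y_3$ meet at
the two ends of $I$. The roots $y_1,y_2$ cross at $m$ nodes, over points
$x_1,\dots,x_m$.
\end{itemize}
By choosing how many roots of each $h_w$ are real, we obtain any number
$u_1\le3k-2$ of positive ovals and any number $v_1\le k-2-\kappa$ of negative
ovals.

\emph{Step 3: the plane curve.} Choose the coordinate $x=\xi_1/\xi_0$ so that
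$I\subset(-\infty,0)$ and $x_1<\dots<x_m$. The form
$a=\prod(\xi_1-x_i\xi_0)$ has positive coefficients. Let $y=\eta(\xi_0,\xi_1)$
be a real section through the $m$ nodes, with $\deg\eta=m+1$. Since $W$ is
singular at these points,
\[
F(\xi_0,\xi_1,Y)=a^{-2}\,W(\xi_0,\xi_1,\eta+aY)=aY^3+b_1Y^2+b_2Y+b_3
\]
is a polynomial. It is homogeneous of degree $m+3=2k$, and it has an ordinary
$m$-fold point at $O=[0:0:1]$ with tangent cone $a=0$. For $x\ne x_i$, the map
$Y\mapsto y=\eta+aY$ identifies the line through $O$, minus $O$, with the
fiber over $x$, and it preserves signs. For $x=x_i$, the polynomial $F$ is
quadratic in $Y$. Its leading coefficient is negative, and it has two distinct
real roots, given by the branches of the node.

We can now read off the real curve. For $1\le i<m$, the root $y_3$ over
$(x_i,x_{i+1})$ gives a loop at $O$, which bounds an empty positive petal.
Apart from these $m-1$ loops and the ovals, there is just one further loop at
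$O$. Indeed, leave $O$ along $y_3$ to the right of $x_m$, and come back along
$y_2$. Since $m$ is odd, we emerge to the left of $x_1$ on $y_1$. Follow this
branch once around $\R P^1$, through the zigzags, and cross the nodes again.
We emerge on $y_2$, turn at the left end of $I$, and reach $O$ along $y_3$.

The positive intervals between $y_1$ and $y_2$ are no longer pinched at the
$x_i$, so they form a band over $I$. Running along this band over $I$, and
above all roots elsewhere, we get a closed path in $\{F>0\}$ which meets each
line through $O$ once. This path is one-sided.

\emph{Step 4: smoothing $O$.} We have
\[
u(T_{m,m})=\tfrac12(k-2)(3k-7),\qquad v(T_{m,m})=\tfrac12(k-2)(k-3).
\]
Apply Proposition \ref{prop:glue} to $T_{m,m}$, with the truncation $a$ on the
hypotenuse and the corner $T_{m,m-2}$, for which $s=\lfloor(k-2)^2/4\rfloor$.
For any $(u_2,v_2)\in\G(u(T_{m,m}),v(T_{m,m});s)$ we get an affine curve with
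$u_2$ positive ovals, $v_2$ negative ovals and $m$ arcs. Of these arcs, $m-1$
cut off empty half-discs in the positive sectors of $a$ over the intervals
$(x_i,x_{i+1})$.

Use this curve to smooth $O$. The petals become $m-1$ positive ovals, and the
last arc closes the remaining loop. So the resulting form of degree $2k$ has
shape
\[
(2k-4+u_1+u_2,\ v_1+v_2),
\]
and its positive set is non-orientable. Finally
\[
2k-4+3k-2+u(T_{m,m})=N+1,\qquad k-2-\kappa+v(T_{m,m})=q-\kappa .
\]
By Lemma \ref{lem:table}(2), every pair $(\beta,\alpha)$ of the statement is
among these shapes.
\end{proof}

\subsection{Curves of bidegree (3,3) and a circle}\label{subsec:seeds}

Two circles on a sphere which cross at six points, in the same cyclic order on
both, cut the sphere into six bigons and two hexagons.

\begin{prop}\label{prop:seeds}
Let $e\in\{0,1,2,3\}$. On the ellipsoid there are a plane section $E$ and a
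curve $K=0$ of bidegree $(3,3)$ with five ovals, with the following
properties. One oval crosses $E$ at six points, in the same cyclic order on
both. The other four ovals bound disjoint discs; $e$ of these discs lie in one
bigon, and $4-e$ lie in the hexagons.
\end{prop}
\begin{proof}
We identify the sphere with $\R^2\cup\{\infty\}$ by stereographic projection.

\emph{Case $e=0$.} Take three unit circles centred at the vertices of an
equilateral triangle of side $1.9$. They meet pairwise and leave a triangular
hole in the middle. Perturb their union so that the hole, the three lenses and
the exterior give five ovals. Let $E$ be a circle centred at the centre of the
hole and crossing each of its sides twice.

\emph{Cases $e=1,2$.} Take a curve $C=0$ of bidegree $(2,2)$ with two ovals.
Let $E=\{z=0\}$ pass through three general points of one oval. It crosses this
oval at four points, forming bigons $B_1,\dots,B_4$ which lie alternately in
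the two hemispheres. Let $A$ be a cubic polynomial with six simple zeros on
the side $B_1\cap E$. Put $K=zC+tA$, where $t$ is small and of the sign which
separates the bigons. Then $K=0$ has five ovals, one for each $B_i$ and one
near the second oval of $C$. They bound disjoint discs, since otherwise some
plane section would meet the curve in eight points.

The oval coming from $B_1$ oscillates around $E$ and forms five thin bigons
with it. The sixth bigon is the hemisphere containing $B_1$, with $B_1$
removed. It contains the oval coming from $B_3$. It contains the second oval
of $C$ or not, according to the hemisphere in which we choose $B_1$.

\emph{Case $e=3$.} The cubic $y^2+x^2-x^3=0$ has a solitary node at the origin
and one real branch $(x,y)=(t^2+1,t^3+t)$. Polynomials of degree at most $2$
restrict to it as the polynomials $\phi(t)$ of degree at most $6$ with
$\phi(i)=\phi(-i)$; this common value is the value at the origin. The
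polynomial $(t-\sqrt3)^6$ is of this form, with value $-64$. It comes from a
conic with quadratic part $R=y^2-6\sqrt3\,xy+43x^2$, which is positive
definite. So this conic is an ellipse around the origin, and the branch
touches it from outside.

Replace $(t-\sqrt3)^6$ by $\prod_{j=1}^6(t-\cot\theta_j)$, where the
$\theta_j$ are distinct, close to $\pi/6$ and have sum $\pi$. The value at $i$
is still real. We get an ellipse $E$ around which the branch oscillates, with
six crossings close to each other. We keep the letter $R$ for its quadratic
part and use $R$ as Euclidean metric, so that $E$ is a plane section of the
sphere. Five of the bigons are tiny. The sixth is the unbounded part of
$\{y^2+x^2-x^3>0\}$ outside $E$.

For small $\delta>0$, the cubic $y^2+x^2-x^3=\delta$ has in addition a small
oval around the origin, which lies in a hexagon. On the sphere it is a curve
of bidegree $(3,3)$. After the inversion $(x,y)=(X,Y)/R(X,Y)$ its equation is
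\[
R\,(X^2+Y^2)-X^3-\delta R^3=0,
\]
so the point $\infty$ is a singular point with principal part $Y^4-X^3$. All
monomials of lower weight have degree at most $3$, so they can be added
without changing the bidegree. Smooth this point with the Harnack chart of
$T_{3,4}$, taken with the opposite sign. Since $u(T_{3,4})=3$ and
$v(T_{3,4})=0$, three ovals appear on the positive side of the branch, that
is, in the sixth bigon.
\end{proof}

\subsection{Final constructions and patchworking}\label{subsec:final}

\begin{prop}\label{prop:final-plane}
Every pair $(\alpha,\beta)$ satisfying the conditions of Theorem
\ref{thm:plane} is realized in degree $2k$.
\end{prop}
\begin{proof}
Since $g+1-2q=k^2$, condition (3) says that $\beta\equiv q\pmod4$ when
$\alpha+\beta=g$, and that $\beta\equiv q$ or $q-1\pmod 4$ when
$\alpha+\beta=g-1$. Suppose that $T_{2k,2k}$ has complete corners with
disjoint interiors whose numbers $s(T_i)$ add up to $s$. By Proposition
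\ref{prop:glue} and Lemma \ref{lem:table}(1), all allowed pairs with
$\beta\le q+4s$ are then realized.

\emph{Let $k$ be odd.} The chords from $(0,k)$ to $(2k-1,0)$ and to $(2k-1,1)$
cut off two corners of type $T_{2k-1,k}$. So $s=\frac14(k^2-1)$ and $q+4s=N$.
Only $\beta=N+1$ remains. In this case $\beta\equiv q+1\pmod4$, so
$\alpha+\beta\le g-2$, that is, $\alpha\le q-3$. This forces $k\ge5$, and
Proposition \ref{prop:trigonal} applies.

\emph{Let $k$ be even.} For $k\ge6$ use the corner $T_{2k-1,2k-3}$, with
$s=\frac14k(k-2)$. For $k=4$ use the three corners of type $T_{5,3}$ cut off
by the triangle with vertices $(5,0)$, $(3,5)$, $(0,3)$, so that $s=3$. Put
$s'=\frac14(k-2)^2$. In both cases
\[
4s+4s'\ge k^2\qquad\text{and}\qquad q+4s\ge2k-4 .
\]
Let $(\alpha,\beta)$ be allowed, with $\beta>q+4s$. Then $\beta\ge2k-4$ and
$\alpha<N-4s\le q-1+4s'$. Since $N\equiv q-1\pmod4$, condition (3) gives
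$\alpha\equiv q-1$ when $\alpha+\beta=g$, and $\alpha\equiv q-1$ or $q-2$ when
$\alpha+\beta=g-1$. By Lemma \ref{lem:table}(1) we have
$(\beta,\alpha)\in\G(N+1,q-1;s')$, and Proposition \ref{prop:trigonal}
applies.
\end{proof}

\begin{prop}\label{prop:final-odd}
Every pair $(\alpha,\beta)$ satisfying the conditions of Theorem
\ref{thm:odd} is realized in bidegree $(d,d)$.
\end{prop}
\begin{proof}
The triangle $\Delta_{d,0}=T_{2d,d}$ has the complete corner $T_{2d-1,d}$,
which contains all its interior lattice points. By Propositions
\ref{prop:glue} and \ref{prop:insert}, every pair in $\G(u,v;s)$ is a shape in
bidegree $(d,d)$, where
\[
u=\tfrac14(d-1)(3d-1),\qquad v=\tfrac14(d-1)(d-3),\qquad v+4s=u .
\]
Since $u+v=g$ and $1+u-v=\frac12(d^2+1)$, the conditions of Lemma
\ref{lem:table}(1) are those of the theorem.
\end{proof}

\begin{prop}\label{prop:final-even}
Every pair $(\alpha,\beta)$ satisfying the conditions of Theorem
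\ref{thm:even} is realized in bidegree $(d,d)$.
\end{prop}
\begin{proof}
Recall that $\nu=\frac34d^2-d+1$ and $g=(d-1)^2$. Counting lattice points by
rows gives
\[
u(\Delta_{d,0})=\nu-1,\quad v(\Delta_{d,0})=g-\nu+1,\qquad
u(\Delta_{d,3})=\nu-9,\quad v(\Delta_{d,3})=g-\nu .
\]
We may assume $\alpha\ge\beta$.

The triangle $\Delta_{d,0}$ with one corner $T_{5,3}$ realizes the table
$\G(\nu-1,g-\nu+1;1)$. Since $\nu-1\ge21$ and $g-\nu+1\ge4$, this table
contains all our pairs with $\alpha\le8$, and all those with $\alpha<\nu$ and
$\beta\le2$. So assume that $\alpha\ge9$, and that $\alpha=\nu$ or
$\beta\ge3$.

Take $K$ and $E$ from Proposition \ref{prop:seeds}. Move $E$ to the equator by
a real automorphism of the ellipsoid, in such a way that the bigon with $e$
ovals lies in $\{z>0\}$ and its side on $E$ contains $x\in[0,\infty]$. Choose
the sign of $K$ to be positive on this side. Then $(1+x^2)^3K|_E$ has positive
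coefficients and six negative roots. The function $z^{d-3}K$ is positive in
the bigons and negative in the hexagons, outside the four discs.

The trapezoid $\Delta_{d,3}$ has two corners of type $T_{d-1,d-3}$, at $(0,0)$
and at $(2d,0)$. Together they give $s=2\lfloor(d-2)^2/16\rfloor$. Apply
Proposition \ref{prop:glue} with the truncation $(1+x^2)^3K|_E$ on the top
edge, and then Proposition \ref{prop:insert}. The five empty bigons are closed
by the five positive half-discs along the top edge, and become positive ovals.
The rest of the main component of the chart is one arc, which is closed by the
arc of $K=0$ bounding the sixth bigon. The other ovals of $K$ give $4-e$
positive and $e$ negative ovals. So we obtain all shapes in
\begin{equation}\label{eq:family}
(9-e,\ e)+\G(\nu-9,\ g-\nu;\ s),\qquad e=0,1,2,3 .
\end{equation}

Put $\alpha'=\max(\alpha,\frac12(g+1))$, so that
$(\alpha,\beta)\le(\alpha',g-\alpha')$. For $d\ge6$,
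\[
0\le\nu-\alpha'\le\nu-\tfrac12(g+1)=\tfrac14d^2
\le\tfrac12(d-2)^2+1\le4s+3 .
\]
Hence $\nu-\alpha'=4i+e$ with $0\le i\le s$ and $0\le e\le3$, and
\[
(\alpha',\ g-\alpha')=(9-e,\ e)+(\nu-9-4i,\ g-\nu+4i).
\]
Our assumptions give $(\alpha,\beta)\ge(9-e,e)$, because $e=0$ when
$\alpha=\nu$. So $(\alpha,\beta)$ belongs to \eqref{eq:family}.
\end{proof}

\end{document}
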